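\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\TT}{\mathcal T}
\newcommand{\RR}{\mathcal R}
\newcommand{\FF}{\mathcal F}
\newcommand{\ex}{\mathbf{ex}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\bg}{\boldsymbol\gamma}
\newcommand{\be}{\boldsymbol\eta}
\newcommand{\sV}{\mathsf V}
\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sF}{\mathsf F}
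\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Cluster algebras and periodic Belavin--Drinfeld brackets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gekhtman, Shapiro and Vainshtein conjectured that every Poisson bracket built from a pair of Belavin--Drinfeld $r$-matrices is compatible with a generalized cluster structure on the coordinate ring of the group. We determine exactly when this is true, for all simply connected semisimple groups. The pair defines a partial symmetry of the Dynkin diagram. A cluster structure exists if and only if every periodic component of this symmetry has type $A$ and returns to itself without being reflected. In particular, the conjecture holds for all Belavin--Drinfeld Poisson--Lie structures in types $B$, $C$, $D_{2n}$, $E$, $F$ and $G$, and for all oriented pairs in type $A$. It holds for the Drinfeld double of a simple group precisely when the group is $SL_n$ and the conjecture holds for the group itself.
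\end{abstract}

The coordinate ring of a semisimple group carries the cluster structure of Berenstein, Fomin and Zelevinsky \cite{BFZ}, whose clusters are log-canonical for the standard Poisson--Lie bracket. That bracket is the simplest member of a family classified by Belavin and Drinfeld \cite{BD}. Gekhtman, Shapiro and Vainshtein \cite{GSV12} conjectured that every member of the family has a cluster structure of its own, equivariant for a natural torus action. The conjecture was later extended to brackets built from two $r$-matrices and to Drinfeld doubles, with exchange relations of higher degree permitted \cite{GSV24,GV}.

A pair of $r$-matrices determines a partially defined symmetry $\Phi$ of the Dynkin diagram. Most known results assume that $\Phi$ has no periodic points. Under this assumption the conjecture was proved for $SL_n$ in \cite{GSV24,GSV23} and for $Sp_{2n}$ by Eisner and Stella \cite{ES}. In the periodic case, constructions are available for one bracket on $GL_6$ \cite{GSV22}, for two opposite Cremmer--Gervais $r$-matrices \cite{GSV26}, and for certain doubles of $SL_n$ \cite{GSV18,V}. Yet periodicity is far from exceptional. If $-1$ belongs to the Weyl group, then every nonstandard Poisson--Lie bracket in the classification is periodic. Every Drinfeld double is periodic as well.

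We prove a necessary and sufficient condition for the conjecture to hold, with no restriction on the group or on the pair (Theorem \ref{main}). The condition can be read off the Dynkin diagram. When it holds, we construct the cluster structure. Each cycle of periodic components contributes one exchange relation of higher degree, given by a characteristic polynomial, as anticipated for $SL_n$ in \cite{GSV22}. When it fails, the group contains no invariant log-canonical open torus at all.

Our starting point is the principle of Goodearl and Yakimov \cite{GY,GYP} that clusters should be found among the prime elements of a unique factorization domain, and that the exchange matrix should come out of the construction. Their algebras come with a chain of subalgebras. We use the boundary of an open torus in its place. The torus is found in an open subset of the group which fibres over a double Bruhat cell. In the periodic case this cell has positive codimension, and the fibre coordinates are the coefficients of the characteristic polynomials.

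\section{Prime elements of log-canonical tori}

\subsection{Generalized cluster structures}
In this section $X$ is a smooth irreducible complex affine Poisson variety of dimension $n$. We assume that $R=\CC[X]$ is a unique factorization domain whose units are constant. A torus $S$ with Lie algebra $\fs$ acts on $X$ by Poisson automorphisms. A prime element $z\in R$ is \emph{Poisson} if $\{z,R\}\subseteq zR$. The field of $S$-invariant rational Casimir functions is denoted by $K$.

\begin{definition}
A \emph{seed} consists of free generators $z_1,\dots,z_n$ of $\CC(X)$, a set $\ex\subseteq[1,n]$, a skew-symmetrizable integer matrix $(b_{ik})_{i,k\in\ex}$, and exchange polynomials
\[
P_k=\sum_{j=0}^{d_k}p_{kj}\prod_{i\in\ex}z_i^{\,j[b_{ik}]_++(d_k-j)[-b_{ik}]_+},\qquad k\in\ex .
\]
Here $[b]_+=\max(b,0)$, and $p_{k0},\dots,p_{kd_k}$ are monomials in the \emph{frozen} variables $z_i$, $i\notin\ex$, with no factor common to all of them.

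\emph{Mutation} at $k$ replaces $z_k$ by $z_k'=P_k/z_k$ and reverses the order of the terms of $P_k$. It keeps $P_l$ if $l\ne k$ and $b_{kl}=0$. If $b_{kl}\neq0$, it substitutes the Laurent monomial $(P_k|_{z_l=0})/z_k'$ for $z_k$ in $P_l$ and removes the common Laurent monomial factor.

A \emph{cluster structure} on $X$ is a mutation class of seeds such that all the variables are $S$-eigenvectors in $R$, every seed satisfies $\{z_i,z_j\}\in\CC z_iz_j$, and
\[
R=\bigcap_{\text{seeds}}\CC[z_i^{\pm1}\ (i\in\ex),\ z_j\ (j\notin\ex)].
\]
\end{definition}

Thus our cluster structures are regular, complete, compatible and equivariant, and no frozen variable is inverted. The seeds are those of Chekhov and Shapiro \cite{CS}, with coefficients in the tropical semifield of the frozen variables. They are ordinary seeds when all $d_k=1$. For $d_k>1$ the first and last terms of $P_k$ may share a frozen factor. This possibility appears in \cite{GSV26} under the name of an almost-cluster structure.

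\subsection{Charts}
A \emph{chart} is an $S$-stable open subset $\TT\cong(\CC^*)^n$ of $X$ whose characters are log-canonical. Each seed of a cluster structure defines a chart.

Fix a chart. Its complement is a divisor, and the prime equations $z_1,\dots,z_n\in R$ of the components form a basis of the units of $\CC[\TT]$ modulo scalars. The derivations $\partial_i=z_i^{-1}\{z_i,\cdot\}$ and the elements of $\fs$ act diagonally on Laurent monomials. If $\partial$ is diagonal and a Laurent polynomial $f$ divides $\partial f$, then $f$ is an eigenvector of $\partial$, by comparison of Newton polytopes.

Let $\Lambda_0$ be the group of monomials killed by $\fs$ and all $\partial_i$. It is a direct summand of the group of all monomials. Every common eigenvector of these derivations is a monomial times an element of $\CC[\Lambda_0]$. Applying the previous observation to reduced fractions gives $K=\CC(\Lambda_0)$.

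Put
\[
L_k=\CC[z_i^{\pm1}:i\neq k],\qquad R_k=R[z_i^{-1}:i\ne k],\qquad I_k=L_k\cap z_kR_k .
\]
The prime ideal $I_k$ consists of the relations among the other variables on the divisor $z_k=0$.

\begin{proposition}\label{local}
Suppose that $z_k$ is not Poisson.
\begin{enumerate}
\item[(a)] Every nonzero rational Casimir has order zero along $z_k=0$.
\item[(b)] $I_k$ is generated by an irreducible element $P_k$, and $R_k=L_k[z_k,P_k/z_k]$.
\item[(c)] $P_k$ is an eigenvector of $\fs$ and of $\partial_i$ for $i\neq k$, but not of $\partial_k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Some Hamiltonian vector field is transverse to $E=\{z_k=0\}$ at a general point. A nonzero rational function or top form annihilated by this field has order zero along $E$. This proves (a). It also applies to $\omega=\bigwedge d\log z_i$, which is preserved by all Hamiltonian fields because the bracket is constant in logarithmic coordinates.

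Let $d$ be the height of $I_k$. If $d=0$, then $\omega$ has a pole along $E$, so $d\geq1$. Choose \'etale coordinates $f_1,\dots,f_{n-1}\in L_k$ at a general point of the zero set of $I_k$, with $f_1,\dots,f_d\in I_k$. Write $f_i=z_kf_i'$ for $i\le d$. Up to a function of order zero along $E$,
\[
\omega=z_k^{d-1}\,dz_k\wedge df_1'\wedge\dots\wedge df_d'\wedge df_{d+1}\wedge\dots\wedge df_{n-1}.
\]
Hence $d=1$, and we may take $f_1=P_k$. Moreover $f_1',f_2,\dots,f_{n-1}$ are algebraically independent on $E$. The inclusion $L_k[z_k,f_1']\subseteq R_k$ is therefore injective modulo $z_k$. It becomes an equality when $z_k$ is inverted, so it is an equality.

The derivations in $\fs$ and the $\partial_i$, $i\ne k$, preserve $I_k$, so $P_k$ is an eigenvector of them. If $P_k$ were an eigenvector of $\partial_k$, then $\partial_k$ would preserve $R_k$, and $z_k$ would be Poisson.
\end{proof}

\subsection{From a chart to a cluster structure}
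The idea of recovering a cluster structure from log-canonical coordinates goes back to \cite{GSV03}. The next proof is also related to the description of mutations by blow-ups in \cite{GHK} and to the Laurent phenomenon algebras of \cite{LP}.

\begin{theorem}\label{recog}
Given a chart, let $\ex$ be the set of $k$ for which $z_k$ is not Poisson. Assume the following.
\begin{enumerate}
\item[(A)] Modulo any Poisson prime $z_k$, the other Poisson primes $z_i$ are algebraically independent.
\item[(B)] For $k\in\ex$, the ideal $I_k$ has a generator $1+\rho_{k1}+\dots+\rho_{kd_k}$, where the $\rho_{kj}$ are nonzero scalar multiples of Laurent monomials. The functions $\rho_{kj}^{d_k}/\rho_{kd_k}^{\,j}$, for $k\in\ex$ and $0<j<d_k$, are algebraically independent Casimirs.
\end{enumerate}
Then, after rescaling, the $z_i$ and suitable generators of the $I_k$ form a seed of a cluster structure on $X$. All its cluster variables are prime.
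\end{theorem}

\begin{proof}
Let $z_k$ be Poisson. Then $I_k$ is stable under $\fs$ and all $\partial_i$. If it were nonzero, it would contain a nonzero element of $\CC[\Lambda_0]$. By Proposition \ref{local}(a) this element involves only Poisson primes, contrary to (A). Thus $I_k=0$.

For $k\in\ex$ put $\rho_k=\rho_{kd_k}$. By (B) and Proposition \ref{local}(c), $\partial_i\rho_k=0$ for $i\ne k$, and $\partial_k\rho_k=\delta_k\rho_k$ with $\delta_k\neq0$. Together with (B), this shows that all the $\rho_{kj}$ are multiplicatively independent modulo scalars. So we can rescale the $z_i$ to make their coefficients equal to $1$.

By Proposition \ref{local}(a), the exponent of $z_i$ in $\rho_{kj}$, for $i\in\ex$, has the form $jb_{ik}$. Skew-symmetry of $\{\log\rho_k,\log\rho_l\}$ gives $d_kb_{lk}\delta_l=-d_lb_{kl}\delta_k$. Choose a real linear form on $\CC$ which vanishes on no $\delta_k$. Reversing the order of the terms of $P_k$ where necessary, we make it positive on all $\delta_k$. Then $(b_{ik})$ is skew-symmetrizable. Normalizing each $P_k$ to be a polynomial without monomial factor, we obtain a seed.

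Call a seed \emph{good} if its variables are the primes of a chart, $I_k=0$ for $k\notin\ex$, and for $k\in\ex$ the prime $z_k$ is not Poisson and $I_k=P_kL_k$. We show that mutation at $k$ preserves this property.

For $l\ne k$, the element $P_k|_{z_l=0}$ is not in $I_l$. Indeed, it is nonzero if $l$ is frozen, and it is a monomial if $b_{lk}\neq0$. In the remaining case it equals $P_k$, which is not an associate of $P_l$ by Proposition \ref{local}(c). Hence $z_k'\in R$ is divisible by no $z_l$ with $l\neq k$. It is prime in $R_k$ by Proposition \ref{local}(b), so it is prime in $R$. We have $R_k[z_k'^{-1}]=L_k[z_k'^{\pm1}]$, and this is a chart by Proposition \ref{local}(c). Its $k$-th ideal is again $P_kL_k$. The prime $z'_k$ is not Poisson, since $\{z_k,z_k'\}=\partial_kP_k\notin P_kL_k$.

For $l\neq k$, we have $z_kz_k'=P_k|_{z_l=0}$ on the divisor $z_l=0$. So the old and the new variables generate the same field on that divisor, and the new ideal $I_l'$ has the same height as $I_l$. If $l\in\ex$, it contains the mutated polynomial $P_l'$, which is irreducible. The mutated seed is thus good.

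For a good seed and frozen $k$ we have $R_k=L_k[z_k]$, so $R$ lies in the required intersection. Conversely, an element of the intersection is regular on $\TT$ and along the frozen divisors. It is also regular on the adjacent charts, which contain the general points of the other boundary divisors. Hence it lies in $R$.
\end{proof}

\section{Belavin--Drinfeld brackets}

\subsection{Definition of the brackets}
Let $G$ be a simply connected complex semisimple group of rank $r$. Then $\CC[G]$ is a unique factorization domain with constant units. Fix opposite Borel subgroups $B=HN$ and $B_-=HN_-$. Denote the simple roots by $\Pi$, the fundamental weights by $\omega_\alpha$, the Weyl group by $W$, and put $*=-w_0$. We use the same letters for elements of $W$ and their representatives. Fix a nondegenerate invariant symmetric form on $\fg$, and use it to identify $\fh$ with $\fh^*$. Write $\xi=\xi^-+\xi^0+\xi^+$ for the triangular decomposition of $\xi\in\fg$. For $J\subseteq\Pi$, let $P_J\supseteq B$ and $P_J^-\supseteq B_-$ be the parabolic subgroups, and let $M_J$ be the derived group of their common Levi factor.

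A \emph{Belavin--Drinfeld map} is an isometry $\gamma$ from a subset $\Gamma\subseteq\Pi$ into $\Pi$ without periodic points. It induces an isomorphism $M_\Gamma\to M_{\gamma\Gamma}$. Composing with the projection $N\to N\cap M_\Gamma$ gives nilpotent endomorphisms of $N$ and $\fn$, again denoted by $\gamma$. Let $\gamma^*$ be the adjoint endomorphism of $\fn_-$. For any $J\subseteq \Pi$ we write $\gamma J$ for $\gamma(J\cap\Gamma)$.

A \emph{Cartan part} is a subspace $\fl_0\subset\fh\oplus\fh$ which is Lagrangian for the difference of the two forms, is complementary to the diagonal, and contains $(\alpha,\gamma\alpha)$ for all $\alpha\in\Gamma$. The corresponding $r$-matrix is encoded by the subalgebra
\begin{equation}\label{l}
\fl=\{(a_1,a_2)\in\fg\oplus\fg:\ a_2^+=\gamma a_1^+,\quad a_1^-=\gamma^*a_2^-,\quad (a_1^0,a_2^0)\in\fl_0\},
\end{equation}
which is complementary to the diagonal.

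Let $\fl'$ be a second such subalgebra, with map $\gamma'$. For a function $\phi$ on $G$, define its gradient $\xi\in\fg$ by $d\phi(\dot g)=\langle\xi,\dot gg^{-1}\rangle$. Determine $a\in\fl$ and $a'\in\fl'$ by $a_1-a_2=\xi=\Ad_g(a_1'-a_2')$. The Hamiltonian vector field of $\phi$ is
\begin{equation}\label{ham}
\dot g=a_1g-ga_1'=a_2g-ga_2'.
\end{equation}
Up to sign this is the Poisson bracket of \cite{GSV24,GSV23}. It is Poisson--Lie when $\fl=\fl'$. The brackets obtained by varying the two Cartan parts form the \emph{class} of $(\gamma,\gamma')$.

Let $H_\gamma$ be the subtorus of $H$ with Lie algebra $\{\alpha-\gamma\alpha:\alpha\in\Gamma\}^\perp$. It has dimension $r-|\Gamma|$. The torus $S=H_\gamma\times H_{\gamma'}$ acts on $G$ by left and right translations and preserves all brackets of the class.

\subsection{The main theorem}
Consider the partial isometry $\Phi=*\,\gamma'^{-1}*\gamma$ of $\Pi$, and let $\Pi_0$ be its set of periodic points. Then $\Phi$ is an automorphism of the diagram $\Pi_0$. Let $k_0$ be the number of its orbits on $\Pi_0$.

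\begin{definition}
A \emph{cycle} is a $\Phi$-orbit $C,\Phi C,\dots,\Phi^{\ell-1}C$ of connected components of $\Pi_0$. It is \emph{linear} if $C$ has type $A$ and $\Phi^\ell$ is the identity on $C$.
\end{definition}

\begin{theorem}\label{main}
For every simply connected complex semisimple group $G$ and every pair of Belavin--Drinfeld maps, the following are equivalent.
\begin{enumerate}
\item[(a)] All cycles are linear.
\item[(b)] There is one mutation class of seeds which is a cluster structure on $G$ for every bracket of the class.
\item[(c)] For some bracket of the class, $G$ contains a chart.
\end{enumerate}
When these hold, the cluster structure can be chosen with the following properties. All cluster variables are prime, and $\dim S+k_0$ of them are frozen. In each seed the exchange polynomials are binomials, except for one of degree $|C|+1$ for each cycle. Up to isogeny, $S$ is the largest torus of rescalings of a cluster under which all exchange polynomials are homogeneous.
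\end{theorem}

The implication (b)$\Rightarrow$(c) is clear. We prove (a)$\Rightarrow$(b) in Section \ref{sec:exist} and (c)$\Rightarrow$(a) in Section \ref{sec:obstr}.

\begin{example}
Let $G=SL_n$ and $\gamma\alpha_i=\alpha_{i+1}$ for $i\le n-2$. If $\gamma'=\gamma$, then $\Phi\alpha_i=\alpha_{i+2}$ and there are no cycles. If $\gamma'=\gamma^{-1}$, then $\Phi$ is the identity on $\{\alpha_1,\dots,\alpha_{n-2}\}$. The theorem then gives $n$ frozen variables and one exchange relation of degree $n-1$. This is the case studied in \cite{GSV26}.
\end{example}

\subsection{Double Bruhat cells}\label{sec:DB}
Until Section \ref{sec:appl} we translate $G$ on the right by $w_0^{-1}$. This replaces $\fl'$ by its conjugate. With the conjugate Cartan part renamed $\fl_0'$, we then have
\begin{equation}\label{lp}
\fl'=\{(a_1,a_2):\ a_1^+=\eta a_2^+,\quad a_2^-=\eta^*a_1^-,\quad(a_1^0,a_2^0)\in\fl_0'\}.
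\end{equation}
Here $\eta=*\,\gamma'^{-1}*$ is a Belavin--Drinfeld map, whose domain we denote by $\Gamma'$, and $\fl_0'$ contains $(\eta\alpha,\alpha)$ for $\alpha\in\Gamma'$. Now $\Phi=\eta\gamma$ and $S=H_\gamma\times H_\eta$.

Replacing $\gamma$ and $\eta$ by $0$ in Eqs.~\eqref{l} and \eqref{lp}, and keeping the Cartan parts, gives subalgebras $\bar\fl\subset\fb\oplus\fb_-$ and $\bar\fl'\subset\fb_-\oplus\fb$. We call their bracket \emph{standard}. For $c\in W$ put
\[
G_c=NcB_-\cap B_-N .
\]
This is a translate of the double Bruhat cell $G^{cw_0,w_0}$. It is smooth and affine, and its codimension is the dimension of $N_c=N\cap cN_-c^{-1}$. Write $U\in G_c$ as
\begin{equation}\label{U}
U=ub_1=b_2v^{-1},\qquad u,v\in N,\quad b_1\in cB_-,\quad b_2\in B_- .
\end{equation}
The only ambiguity is $(u,b_1)\mapsto(un^{-1},nb_1)$ with $n\in N_c$. Let $t_1,t_2\in H$ be the Cartan components of $c^{-1}b_1$ and $b_2$. We use the following known facts \cite[Theorem 2.10 and Lemma 2.12]{BFZ}, \cite{KZ}.
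\begin{enumerate}
\item[(D1)] $G_c$ is a Poisson submanifold for the standard bracket. It contains an $H\times H$-stable open torus $\TT_c$ whose characters are log-canonical.
\item[(D2)] Up to scalars, the units of $\CC[G_c]$ are the characters of $(t_1,t_2)\in H\times H$. They form a direct summand of rank $2r$ in the character lattice of $\TT_c$.
\end{enumerate}
Here $\TT_c$ is a cluster torus, and the units are the monomials in the frozen variables. The same torus works for all Cartan parts, since changing them adds a bivector from $\bigwedge^2(\fh\oplus\fh)$.

\subsection{Poisson normal elements}
For $\alpha\in\Pi$ let $V_\alpha$ be the simple $G$-module of lowest weight $-\omega_\alpha$. Let $v_\alpha$ be a lowest weight vector and $v_\alpha^*$ the corresponding coordinate. For $J\subseteq\Pi$ let $V_\alpha^J$ be the sum of the weight spaces with weights in $-\omega_\alpha+\mathbb ZJ$. It is a submodule for $P_J^-$ and a quotient module for $P_J$.

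For $\alpha\in\Gamma$ we obtain a linear map
\[
\bg:V_\alpha\twoheadrightarrow V_\alpha^\Gamma\cong V_{\gamma\alpha}^{\gamma\Gamma}\hookrightarrow V_{\gamma\alpha},\qquad v_\alpha\mapsto v_{\gamma\alpha}.
\]
It satisfies $\bg\circ x=\gamma(x)\circ\bg$ for $x\in N$, and
\begin{equation}\label{inter}
a_2\bg-\bg a_1=\big(\omega_\alpha(a_1^0)-\omega_{\gamma\alpha}(a_2^0)\big)\bg\qquad\text{for }a\in\fl .
\end{equation}
Define $\be:V_\alpha\to V_{\eta\alpha}$ for $\alpha\in\Gamma'$ in the same way.

Form a directed graph with two vertices $\alpha,\alpha'$ for each $\alpha\in\Pi$, and with arrows $\alpha\to(\gamma\alpha)'$ and $\alpha'\to\eta\alpha$. Its components are $k_0$ circuits and $2r-|\Gamma|-|\Gamma'|=\dim S$ paths. Attach the operators $g$ and $g^{-1}$ on $V_\alpha$ to the vertices $\alpha$ and $\alpha'$, and attach $\bg$ and $\be$ to the arrows. Compose the operators along a component $\pi$. Define $F_\pi\in\CC[G]$ to be the trace of the composite if $\pi$ is a circuit, and its matrix coefficient between the lowest weight vectors if $\pi$ is a path. These functions play the role of the determinants of staircase matrices in \cite{GSV24,GSV22}. For $\alpha\in\Pi_0$ put
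\[
\Theta=g\,\be\, g^{-1}\bg:V_\alpha\to V_{\Phi\alpha}.
\]

\begin{lemma}\label{F}
\begin{enumerate}
\item[(a)] Each $F_\pi$ is an $S$-eigenvector, and $F_\pi^{-1}\{F_\pi,\cdot\}\in\fs$.
\item[(b)] If $\Phi^j\alpha=\alpha$, the ratios of the nonzero eigenvalues of $\Theta^j$ on $V_\alpha$ are constant along Hamiltonian flows and $S$-orbits.
\item[(c)] For each $\pi$ there is a point of $G$ at which $F_\pi$ vanishes, no other $F_{\pi'}$ vanishes, and the differentials of all these functions are independent.
\end{enumerate}
\end{lemma}

\begin{proof}
The torus $H_\gamma$ commutes with $\bg$ up to scalars, and likewise $H_\eta$ with $\be$. This gives the statements about $S$.

Along a Hamiltonian flow, $g$ has derivative $a_1g-ga_1'$ and $g^{-1}$ has derivative $a_2'g^{-1}-g^{-1}a_2$. In the derivative of a composite, the two terms next to an arrow combine to a scalar by Eq.~\eqref{inter} and its analog for $\be$. In particular $\dot\Theta\in[a_1,\Theta]+\CC\Theta$, which proves (b). The terms at the ends of a path are scalars too: $v_\alpha^*$ is an eigenvector of $a_1$ for $\alpha\notin\Gamma$, the vector $v_\alpha$ is an eigenvector of $a_2$ for $\alpha\notin\gamma\Gamma$, and similarly for $a'$. Thus $\dot F_\pi/F_\pi$ is a linear form in $(a^0,a'^0)\in\fl_0\oplus\fl_0'$. It vanishes on the vectors $(\beta,\gamma\beta)\in\fl_0$ and $(\eta\beta,\beta)\in\fl_0'$. Hence it equals $\langle h,\xi\rangle+\langle h',\Ad_g^{-1}\xi\rangle$ for a fixed $(h,h')\in\fs$. This proves (a).

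Choose cocharacters $\rho,\rho'$ of $H$ that are positive on all $\alpha-\gamma\alpha$ and on all $\alpha-\eta\alpha$, respectively. After multiplication by a power of $t$, the operator $\rho(t)^{-1}\bg\rho(t)$ tends to $v_{\gamma\alpha}\otimes v_\alpha^*$ as $t\to0$, and similarly for $\be$. So a multiple of $F_\pi(\rho(t)g\rho'(t)^{-1})$ tends to the product, over the vertices of $\pi$, of the minors
\[
\Delta_\alpha(g)=v_\alpha^*(gv_\alpha),\qquad\Delta_{\alpha'}(g)=\Delta_\alpha(g^{-1}).
\]
These $2r$ minors are prime. On the zero set of any one of them the others are algebraically independent, by (D2) for $c=s_\alpha$ and inversion. So (c) holds for the limit functions. By the implicit function theorem it holds for small $t$, and hence for the $F_\pi$.
\end{proof}

\section{Open subsets fibred over double Bruhat cells}

\subsection{A Poisson correspondence}
Let $c$ lie in the Weyl group of $\Pi_0$. Define
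\[
Z_c=\{(g,x,y)\in G\times N\times N:\ b_1:=x^{-1}g\,\eta(y)\in cB_-,\quad b_2:=\gamma(x)^{-1}gy\in B_-\}.
\]
Put
\[
U=\gamma(x)^{-1}g\,\eta(y),\qquad u=\gamma(x)^{-1}x,\qquad v=\eta(y)^{-1}y .
\]
Then Eq.~\eqref{U} holds. The map $x\mapsto u$ is an automorphism of the variety $N$, with inverse $u\mapsto\cdots\gamma^2(u)\gamma(u)u$. The same is true of $y\mapsto v$. Hence $Z_c$ is the variety of all factorizations \eqref{U}. It is smooth of dimension $\dim G$, and $U:Z_c\to G_c$ is a trivial $N_c$-bundle. The torus $S$ acts on $Z_c$, conjugating $x$ and $y$, and the maps $g$ and $U$ are equivariant.

On $Z_c$ we have
\[
\Theta=x\psi x^{-1},\qquad\psi=b_1\be\, b_2^{-1}\bg .
\]
For $\alpha\in\Pi_0\subseteq J$, the operator $\psi$ maps $V_\alpha^J$ into $V_{\Phi\alpha}^{\Phi J}$. Write $V_\alpha^0=V_\alpha^{\Pi_0}$. It follows that a high power of $\psi$ takes values in the spaces $V_\alpha^0$, and $\psi:V_\alpha^0\to V_{\Phi\alpha}^0$ is invertible. The nonzero eigenvalues in Lemma \ref{F}(b) are therefore the eigenvalues of $\psi^j$ on $V_\alpha^0$.

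For $c=1$, the first assertion below is a form of \cite[Theorem 3.1]{GSV23}.

\begin{proposition}\label{poisson}
On the open set where $g:Z_c\to G$ is \'etale, pull back the bracket \eqref{ham}. Then $U$ is a Poisson map to $G_c$ with the standard bracket. Along the Hamiltonian flow of a function $\phi(U)$,
\[
\dot\psi\in[d_1,\psi]+\CC\psi\qquad\text{with }d_1\in\fb_-\cap\Ad_c\fb_- .
\]
If $\phi$ is the logarithm of an $H\times H$-eigenvector, then $d_1^0$ is constant.
\end{proposition}

\begin{proof}
Describe a tangent vector by $\sV=\Ad_{\gamma(x)}^{-1}(\dot gg^{-1})$, $\sX=x^{-1}\dot x$ and $\sY=y^{-1}\dot y$. Then $\dot UU^{-1}=\sV-\gamma\sX+\Ad_U\eta\sY$. Tangency to $Z_c$ means that
\begin{equation}\label{tang}
\begin{aligned}
\dot b_1b_1^{-1}&=\Ad_u^{-1}\sV-\sX+\Ad_{b_1}\eta\sY\ \in\Ad_c\fb_-,\\
\dot b_2b_2^{-1}&=\sV-\gamma\sX+\Ad_{b_2}\sY\ \in\fb_- .
\end{aligned}
\end{equation}
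Let $\bar\xi$ be the gradient at $U$ of a local extension of $\phi$. Write
\begin{equation}\label{std}
\bar\xi=\Ad_u\bar a_1-\bar a_2=\Ad_U\bar a_1'-\Ad_{b_2}\bar a_2',\qquad\bar a\in\bar\fl,\quad\bar a'\in\bar\fl'.
\end{equation}
The standard Hamiltonian vector of $\phi$, translated on the right to the identity, is $\bar\sV=\Ad_u\bar a_1-\Ad_U\bar a_1'$.

Since $g$ is \'etale, there are Lagrange multipliers $\nu_1\in\Ad_c\fn_-$ and $\nu_2\in\fn_-$ such that the linear form
\[
\langle\bar\xi,\dot UU^{-1}\rangle+\langle\nu_1,\dot b_1b_1^{-1}\rangle+\langle\nu_2,\dot b_2b_2^{-1}\rangle
\]
in $(\sV,\sX,\sY)$ does not involve $\sX$ and $\sY$. The gradient of $\phi(U)$ as a function of $g$ is then $\xi=\Ad_{\gamma(x)}(\bar\xi+\Ad_u\nu_1+\nu_2)$. For $e,e'\in\fn$ consider
\[
l=(\bar a_1+\nu_1+e,\ \bar a_2-\nu_2+\Ad_ue),\qquad
l'=(\bar a_1'+\Ad_{b_1}^{-1}\nu_1+\Ad_ve',\ \bar a_2'-\Ad_{b_2}^{-1}\nu_2+e').
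\]
Their Cartan components are those of $\bar a$ and $\bar a'$. The vanishing of the coefficients of $\sX$ and $\sY$ says that $l_1^-=\gamma^*l_2^-$ and $l_2'^-=\eta^*l_1'^-$. The operator $\Ad_u-\gamma=\Ad_{\gamma(x)}^{-1}(1-\gamma)\Ad_x$ is invertible on $\fn$, and so is $\Ad_v-\eta$. Hence we can choose $e$ and $e'$ so that
\[
\Ad_ue=l_2^+=\gamma l_1^+,\qquad\Ad_ve'=l_1'^+=\eta l_2'^+ .
\]
Then $l\in\fl$ and $l'\in\fl'$. Direct substitution shows that $a=\Ad_{(x,\gamma(x))}l$ and $a'=\Ad_{(\eta(y),y)}l'$ are the elements attached to $\xi$ in Eq.~\eqref{ham}. So the Hamiltonian vector has
\[
\sV=\Ad_ul_1-\Ad_Ul_1'=l_2-\Ad_{b_2}l_2'.
\]

Put $\sX=l_1^+$ and $\sY=l_2'^+$. The elements $d=l-(\sX,\gamma\sX)\in\fl$ and $d'=l'-(\eta\sY,\sY)\in\fl'$ have both components in $\fb_-$, and $d_1=\bar a_1^0+\nu_1^-$ also lies in $\Ad_c\fb_-$. The expressions in Eq.~\eqref{tang} become $d_i-\Ad_{b_i}d_i'$. So $(\sV,\sX,\sY)$ is tangent to $Z_c$, and it is the lift of the Hamiltonian vector. It has
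\[
\dot UU^{-1}=\sV-\Ad_ue+\Ad_U\Ad_ve'=\bar\sV,
\]
as required. Since $\dot b_i=d_ib_i-b_id_i'$, the formula for $\dot\psi$ follows from Eq.~\eqref{inter}. Finally, $d_1^0=\bar a_1^0$ is a fixed linear function of $\bar\xi^0$.
\end{proof}

\subsection{Casimir functions}

\begin{lemma}\label{leaf}
\begin{enumerate}
\item[(a)] At each point of $G_c$, the standard Hamiltonian vectors and $\fs$ span a subspace of the tangent space of codimension at most $\dim\ker(c\Phi-1)$, the kernel being taken on $\CC\Pi_0$.
\item[(b)] The field $K$ of the bracket \eqref{ham} has transcendence degree at most $k_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\bar\xi\in\fg$ annihilate the span, and write it as in Eq.~\eqref{std}. Then $\bar\sV=0$, so $\bar a_i=\Ad_{b_i}\bar a_i'$ for $i=1,2$. Hence $\bar a_2'\in\fh$ and $\bar a_1\in\fh+\Lie N_c$, and we have $\bar a_1^0=c\,\bar a_1'^0$ and $\bar a_2^0=\bar a_2'$. Orthogonality to $\fs$ gives $\bar a^0=(\beta,\gamma\beta)$ and $\bar a'^0=(\eta\beta',\beta')$ with $\beta\in\CC\Gamma$ and $\beta'\in\CC\Gamma'$. Thus $\beta=c\Phi\beta$. Modulo $\CC\Pi_0$, the operator $c$ is the identity and $\Phi$ is nilpotent, so $\beta\in\CC\Pi_0$. The covector $\bar\xi$ is determined by $\beta$ and by $\bar a_1^+\in\Lie N_c$. Since $G_c$ has codimension $\dim N_c$, this proves (a).

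Take $c=1$ and the point $(t,1,1)\in Z_1$ with $t\in H$. For $\sV=0$, Eq.~\eqref{tang} gives $\Ad_t\sY=\gamma\sX$ and $\sX=(\Ad_t\eta\Ad_t^{-1})\gamma\sX$. For suitable $t$ the operator in parentheses is arbitrarily small, so $g$ is \'etale at this point. By Proposition \ref{poisson}, $K$ embeds in the field of invariant Casimirs of $Z_1=G_1$. Now (b) follows from (a).
\end{proof}

\subsection{Open embeddings}
Let $o$ be the base point of $G/B_-$. A \emph{$J$-residue} is a translate of $P_J^-o$. The residue $\RR_0=P_{\Pi_0}^-o$ is the product of the flag varieties $\FF_C$ of the groups $M_C$, where $C$ runs over the components of $\Pi_0$.

Choose one component $C$ in each cycle. We use two elements of the form $c=\prod c_C$, where $c_C$ is represented in $M_C$ and the product is over the chosen components.
\begin{itemize}
\item The \emph{long} element. Each $c_C$ is the longest element of the Weyl group of $C$.
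\item The \emph{cyclic} element, defined when all cycles are linear. Write $C=\{\alpha_1,\dots,\alpha_{m-1}\}$ and identify $M_C$ with $SL_m$, so that $N\cap M_C$ is upper triangular in the basis $\varepsilon_1,\dots,\varepsilon_m$. Then $c_C$ is the permutation $\varepsilon_j\mapsto\varepsilon_{j+1}$, with indices modulo $m$.
\end{itemize}

The map $xo\mapsto\gamma(x)o$ on $No$ extends to $P_\Gamma o$ by $\gamma(nho)=\gamma(h)o$, for $n$ in the unipotent radical of $P_\Gamma$ and $h\in M_\Gamma$. Points in a common $J$-residue are sent to points in a common $\gamma J$-residue. To see this, move both points into $No$ by an element of $M_\Gamma$. For $J\subseteq\Gamma$, the set $P_\Gamma o$ is a union of $J$-residues, each mapped isomorphically onto a $\gamma J$-residue. The same statements hold for $\eta$.

Let $\Omega$ be the union of $No$ and the cells $Ns_\alpha o$, $\alpha\in\Gamma$. Define $\Omega'$ in the same way using $\Gamma'$. The map $\kappa(xo)=xco$, $x\in N$, has a projective target, so it extends in codimension one. Being $N$-equivariant, it extends to all of $\Omega$. It preserves each $\Pi_0$-residue. Put
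\[
Z_c^+=\{(g,p,q)\in G\times\Omega\times\Omega':\ g\,\eta(q)=\kappa(p),\quad gq=\gamma(p)\}.
\]
The variety $Z_c$ is the open subset of $Z_c^+$ on which $p=xo$ and $q=yo$ lie in $No$.

\begin{theorem}\label{embed}
If $c$ is the long or the cyclic element, then $g:Z_c^+\to G$ is an open embedding.
\end{theorem}

\begin{proof}
Counting equations, every component of $Z_c^+$ has dimension at least $\dim G$. So it suffices to prove injectivity. Then $Z_c^+$ is irreducible and birational to $G$, and Zariski's main theorem applies.

On $\RR_0\cap\Omega$, the map $\kappa$ is the identity on the factors that were not chosen. On a chosen factor it is constant if $c$ is long. If $c$ is cyclic, it sends a flag $(\sF_j)$, with $\dim\sF_j=j$, to
\[
(\CC\varepsilon_1+\sF_{j-1})_{0<j<m}.
\]
This holds on the open cell by equivariance. It extends to the cells of codimension one, because $\varepsilon_1\in\sF_{m-2}$ is a condition of codimension two.

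The same description applies, after translation, to every $\Pi_0$-residue meeting $\Omega$. Such a residue is $n\RR_0$ or $ns_\alpha\RR_0$, with $n\in N$ and $\alpha\in\Gamma\setminus\Pi_0$. In the second case it meets $\Omega$ inside $P_\alpha o$. There $\kappa$ is $P_\alpha$-equivariant, since $P_\alpha\cap B_-$ fixes $co$.

Now let $(g,p,q)$ and $(g,\tilde p,\tilde q)$ belong to $Z_c^+$. Let $J$ be the smallest set for which $p$ and $\tilde p$ lie in a common $J$-residue. Both points satisfy
\[
\theta(p)=\kappa(p),\qquad\theta:=g\circ\eta\circ g^{-1}\circ\gamma .
\]
Hence $J\subseteq\Pi_0\cup\Phi J$, which forces $J\subseteq\Pi_0$. The map $\theta$ restricts to an automorphism of the $\Pi_0$-residue containing $p$ and $\tilde p$, and it permutes the factors according to $\Phi$. Along a cycle of length $\ell$, all components of $p$ are determined by the chosen one, $\sF$, and $\theta^\ell\sF=\kappa(\sF)$. If $c$ is long, this equation determines $\sF$. If $c$ is cyclic, then $\theta^\ell\in PGL_m$, and the equation reads
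\[
\sF_j=\theta^{-\ell}(\CC\varepsilon_1+\sF_{j-1}).
\]
This determines $\sF$ recursively. Thus $p=\tilde p$, and $q=\tilde q$.
\end{proof}

Flags generated by the iterates of a vector, as in the last step, also underlie the seeds of \cite{GSV18}. From now on we regard $Z_c\subseteq Z_c^+$ as open subsets of $G$. Let $Y\subseteq Z_c$ be the preimage of $\TT_c$. Let $z_i$ be the prime equations of the components of $G\setminus Y$. Up to scalars they form a basis of the characters of $\TT_c$. Let $\ft$ be the span of $\fs$ and the derivations $\partial_i=z_i^{-1}\{z_i,\cdot\}$. By Proposition \ref{poisson}, it consists of commuting Poisson derivations of $\CC[Y]$.

\section{Cluster structures for linear cycles}\label{sec:exist}

In this section all cycles are linear and $c$ is the cyclic element. A Coxeter element has no nonzero fixed vector, so neither has $c\Phi$ on $\CC\Pi_0$. By Lemma \ref{leaf}(a), $G_c$ has no $S$-stable Poisson divisor, and $\ft$ acts on functions of $U$ through a surjection onto $\Lie\TT_c$.

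\subsection{Construction of the chart}
Consider a chosen component $C=\{\alpha_1,\dots,\alpha_{m-1}\}$ in a cycle of length $\ell$. Let $A$ be the matrix of $\psi^\ell$ on $V_{\alpha_{m-1}}^0=\CC^m$. It is $c_C$ times an invertible lower triangular matrix. Thus $A_{ij}=0$ for $2\le i\le j$, and the entries $A_{j+1,j}$ are units on $Z_c$. Put $\sigma_j=\tr\bigwedge^jA$.

The group $N_c$ is the product of the groups $N_{c_C}$. The factor $N_{c_C}$ adds arbitrary multiples of the other rows of $A$ to its first row, and it does not change the matrices of the other cycles. So the entries $A_{11},\dots,A_{1,m-1}$, taken over all cycles, are coordinates on the fibres of $U$. The remaining entries are functions of $U$. The function $\sigma_j$ is linear in $A_{1j},\dots,A_{1m}$, and the coefficient of $A_{1j}$ is the unit $\pm A_{21}\cdots A_{j,j-1}$. Hence $\sigma_1,\dots,\sigma_{m-1}$ may also be used as fibre coordinates.

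On $V^0_{\alpha_{m-j}}\cong\bigwedge^j\CC^m$, the operators $\psi^\ell$ and $\bigwedge^jA$ come from the same automorphism of $\FF_C$, so they differ by a unit. Therefore $\sigma_j$ is a unit times $F_\pi$, where $\pi$ is the circuit through $\alpha_{m-j}$. We conclude that $U$ and the circuit functions give an isomorphism
\begin{equation}\label{prod}
Z_c\cong G_c\times\CC^{k_0}.
\end{equation}
By Proposition \ref{poisson} and Lemma \ref{F}(a),
\[
\TT=\TT_c\times(\CC^*)^{k_0}
\]
is a chart of $G$ for every bracket of the class. By Lemma \ref{F}(b), the functions $\sigma_j^m/\sigma_m^{\,j}$ are invariant Casimirs.

\subsection{The boundary divisors}

\begin{lemma}\label{boundary}
The functions $F_\pi$ attached to paths are prime. The components of $G\setminus Z_c$ are their zero sets, together with divisors $E_\alpha$ $(\alpha\in\Gamma)$ and $E'_\alpha$ $(\alpha\in\Gamma')$ which meet $Z_c^+$. At a general point of $E_\alpha$ we have $p\in Ns_\alpha o$ and $q\in No$. At a general point of $E_\alpha'$ we have $p\in No$ and $q\in Ns_\alpha o$.
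\end{lemma}

\begin{proof}
We first show that these loci in $Z_c^+$ are nonempty. They then have codimension one, being preimages of Cartier divisors.

For $\alpha\in\Gamma$ write $\kappa(s_\alpha o)=ho$ with $h\in G$. The set $s_{\gamma\alpha}B_-N$ is open and right $N$-stable, and $NhB_-N$ is dense. So $s_{\gamma\alpha}B_-N$ meets $NhB_-$. Write a common point as $U_0=ub_1=b_2v^{-1}$, with $u,v\in N$, $b_1\in hB_-$ and $b_2\in s_{\gamma\alpha}B_-$. Determine $x,y$ from $u,v$ as before, and put $g=\gamma(x)U_0\eta(y)^{-1}$. Then $(g,xs_\alpha o,yo)\in Z_c^+$.

For $\alpha\in\Gamma'$, the same construction gives a point $(g,xo,ys_\alpha o)$ from any point of $NcB_-s_{\eta\alpha}\cap B_-s_\alpha N$. This intersection is nonempty if $NcB_-s_{\eta\alpha}Ns_\alpha B_-$ contains $1$. The latter set is a union of $(N,B_-)$ double cosets, so it suffices to see that it is dense. The divisor $\overline{Ns_\alpha o}$ is stable under $s_{\eta\alpha}$, since $\eta\alpha\ne\alpha$, and it is not stable under $B_-$. Density follows.

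We have found $|\Gamma|+|\Gamma'|$ boundary components meeting $Z_c^+$. Next we show that the path functions vanish nowhere on $Z_c^+$. For a flag $p=ho$ let $[p]_\alpha=\CC hv_\alpha$. At a point of $Z_c^+$ we have
\[
g[\eta q]_\alpha=[p]_\alpha\ \ (\alpha\notin\Pi_0),\qquad\bg[p]_\alpha=[\gamma p]_{\gamma\alpha},\qquad g^{-1}[\gamma p]_\alpha=[q]_\alpha,\qquad\be[q]_\alpha=[\eta q]_{\eta\alpha}.
\]
At the start of a path, $v_\alpha$ spans $[\eta q]_\alpha$ or $[\gamma p]_\alpha$. At its end, $v_\alpha^*$ is nonzero on $[p]_\alpha$ or $[q]_\alpha$. So $F_\pi\neq0$.

By Lemma \ref{F}(c), each of the $2r-|\Gamma|-|\Gamma'|$ path functions has a simple prime factor which divides no other $F_{\pi'}$. This brings the number of known boundary components to $2r$. By (D2) and Eq.~\eqref{prod} there are exactly $2r$. So the list is complete, and the path functions have no further factors.
\end{proof}

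We call $E_\alpha$ \emph{special} if $\alpha$ is the root $\alpha_1$ of a chosen component. These roots are the only simple roots occurring in $N_c$.

\begin{lemma}\label{mu}
Let $E$ be one of the divisors $E_\alpha$, $E_\alpha'$. There is a rational function $\mu$ of $U$ which is an $H\times H$-eigenvector of nonzero weight, has order zero along $E$, and has the following property.
\begin{enumerate}
\item[(a)] If $E$ is not special, then $\mu=1$ on $E$.
\item[(b)] If $E$ is special and $A$ is the matrix of its cycle, then $\mu=\lambda^m/\sigma_m$ for a rational function $\lambda$ of $U$. The $\sigma_j$ are regular along $E$, the function $\sigma_m$ has order zero, and $\det(\lambda-A)$ vanishes on $E$.
\end{enumerate}
In both cases $E$ is not a Poisson divisor.
\end{lemma}

\begin{proof}
Let $E=E_\alpha$. Write $x_\beta(t)=\exp(te_\beta)$, with $\gamma e_\alpha=e_{\gamma\alpha}$. Near a general point of $E$ we have $x=n\,x_\alpha(t)$, where $n$ lies in the unipotent radical of $P_\alpha$, both $n$ and $y$ are regular, and $t$ has a pole. Hence $U=x_{\gamma\alpha}(-t)U_0$, with $U_0$ a regular map to $G$.

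In $V_{\gamma\alpha}$ let $v_1^*$ be the coordinate of the weight vector $e_{\gamma\alpha}v_{\gamma\alpha}$. Choose a weight vector $\zeta$ with $v_{\gamma\alpha}^*(U_0\zeta)\ne0$ on $E$. Then
\[
\bar t=-v_1^*(U\zeta)/v_{\gamma\alpha}^*(U\zeta)
\]
is a function of $U$ of left weight $\gamma\alpha$, and $\bar t-t$ is regular along $E$.

If $E$ is not special, the $\alpha$-coordinate $\chi_\alpha(u)$ of $u\in N$ is a function of $U$ of left weight $\alpha$. It also differs from $t$ by a regular function, since $\gamma\alpha\neq\alpha$. Take $\mu=\chi_\alpha(u)/\bar t$. The divisors $E_\alpha'$ are treated in the same way, using $y$, $v$, $\eta$ and $U^{-1}$.

Let $E$ be special. The restriction of $n^{-1}\Theta^\ell n$ to $\CC^m$ is $x_\alpha(t)Ax_\alpha(-t)$, so this matrix is regular along $E$. It is invertible there, because it represents the automorphism $\theta^\ell$ from the proof of Theorem \ref{embed}. Its second row is $(A_{21},-tA_{21},0,\dots,0)$. Hence $A_{21}$ vanishes on $E$, and $\lambda=-\bar tA_{21}$ restricts on $E$ to a nonzero eigenvalue. The units $A_{21}$ and $\sigma_m$ are $H\times H$-eigenvectors by (D2), and thus so is $\mu=\lambda^m/\sigma_m$.

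To find the weight of $\mu$, let $\varpi\in\QQ C$ be the weight of $\varepsilon_1$ for $M_C$. Replacing $U$ by $hU$, with $h\in H$, replaces $b_i$ by $hb_i$. Following $\varepsilon_1$ through the triangular factors of $\psi^\ell$, we see that $A_{21}^m/\sigma_m$ has left weight $m\big((1-\gamma)\sum_{i=0}^{\ell-1}\Phi^i\varpi-\alpha\big)$. So $\mu$ has left weight
\[
m(1-\gamma)\Big(\sum_{i=0}^{\ell-1}\Phi^i\varpi-\alpha\Big).
\]
This is nonzero, since $\varpi\neq\alpha$ and $\gamma$ is nilpotent.

In both cases $\mu|_E$ is algebraic over the restrictions to $E$ of invariant Casimirs. Therefore
\begin{equation}\label{kill}
\text{every element of $\ft$ which is regular along $E$ and tangent to $E$ kills $\mu|_E$.}
\end{equation}
If $E$ were Poisson, this would apply to all of $\ft$. But $\ft$ maps onto $\Lie\TT_c$, which contains the image of $\fh\oplus\fh$. So some element of $\ft$ multiplies $\mu$ by a nonzero scalar, a contradiction.
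\end{proof}

\subsection{The exchange relations}
We now prove (a)$\Rightarrow$(b) in Theorem \ref{main} by applying Theorem \ref{recog} to $\TT$.

The primes $z_i$ whose divisors meet $Z_c$ are not Poisson, because $G_c$ has no $S$-stable Poisson divisor. By Lemmas \ref{boundary} and \ref{mu}, the Poisson primes among the $z_i$ are therefore the path functions. Every prime factor of a circuit function is Poisson by Lemma \ref{F}(a), and it is not a path function by Lemma \ref{F}(c). In view of Eq.~\eqref{prod}, the circuit functions are prime. So the primes of $\TT$ are the $z_i$ and the circuit functions, and the Poisson ones are exactly the $F_\pi$. Condition (A) follows from Lemma \ref{F}(c).

Let $z_k$ be a prime which is not Poisson, with divisor $E$. Let $\ft_k$ be the span of $\fs$ and the $\partial_i$, $i\neq k$. Its image in $\Lie\TT_c$ has codimension at most one. There are two possibilities.
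\begin{enumerate}
\item[(i)] $I_k\cap\CC[\TT_c]\ne0$. Then $P_k$ can be taken free of the circuit functions. It is an eigenvector of $\ft_k$, so its exponents lie on a line. Being irreducible, it is a binomial.
\item[(ii)] $I_k\cap\CC[\TT_c]=0$. Then the order along $E$ of an element of $\CC[\TT_c]$ is its lowest degree in $z_k$.
\end{enumerate}
If $E$ meets $Z_c$, we are in case (i) by Eq.~\eqref{prod}. Suppose that $E$ is one of the nonspecial divisors $E_\alpha,E'_\alpha$. Write $\mu=f/f'$, with $f,f'\in\CC[\TT_c]$ eigenvectors of different weights. They have no common monomial, yet $f-f'$ has larger order along $E$ than $f'$. This excludes (ii).

Suppose that $E$ is special. By Proposition \ref{local}(a), the Casimirs $\sigma_j^m/\sigma_m^{\,j}$ have order zero along $E$. So all $\sigma_j$ have order zero, and they are scalar multiples of monomials in $L_k$. Let $F$ be the circuit function dividing $\sigma_1$. The function
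\[
\det(\lambda-A)=\sum_{j=0}^m(-1)^j\sigma_j\lambda^{m-j}
\]
vanishes on $E$, while its derivative $-\sigma_1\lambda^{m-1}/F$ with respect to $F$ does not. In case (i), $\partial/\partial F$ would preserve $R_k=L_k[z_k,P_k/z_k]$ and kill $z_k$, which is therefore impossible.

So we are in case (ii). The specializations $\lambda_0$ and $\mu_0$ of $\lambda$ and $\mu$ at $z_k=0$ are nonzero rational functions of the other $z_i$, and these $z_i$ are algebraically independent on $E$. By \eqref{kill}, $\ft_k$ kills $\mu_0$. Some element of $\fh\oplus\fh$ multiplies $\mu_0$ by a nonzero scalar. Hence $\mu_0$ is an eigenvector of all of $\Lie\TT_c$. It is thus a scalar multiple of a monomial, and so is $\lambda_0$. The element
\[
\det(1-\lambda_0^{-1}A)=1+\rho_1+\dots+\rho_m,\qquad\rho_j=(-1)^j\sigma_j\lambda_0^{-j},
\]
belongs to $I_k$. It is irreducible, because it is linear in $F$ with a monomial as coefficient. So it generates $I_k$.

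The functions $\rho_j^m/\rho_m^{\,j}=\sigma_j^m/\sigma_m^{\,j}$, $0<j<m$, are Casimirs. Taken over all cycles they are algebraically independent, since each involves exactly one circuit function and these are distinct. This proves (B).

Theorem \ref{recog} now gives a cluster structure with the stated frozen variables and degrees. The chart and the ideals $I_k$ do not depend on the Cartan parts, so the same seeds serve for the whole class. The rescalings under which all $P_k$ are homogeneous are those fixing all $\rho_{kj}$. They form a group of dimension $\dim G-|\ex|-k_0=\dim S$. As $S$ acts on $G$ with finite kernel, the last assertion of Theorem \ref{main} follows. \qed

\section{The obstruction for nonlinear cycles}\label{sec:obstr}

We prove (c)$\Rightarrow$(a). Assume that $G$ has a chart, and let $c$ be the long element.

\subsection{Twisted conjugacy classes}
Let $M=\prod M_C$, the product being over the chosen components. Let $T$, $B_M$ and $N_M=N_c$ be its intersections with $H$, $B$ and $N$. Let $\bar T$ be the image of $T$ in the adjoint group. The maps $\Phi^\ell|_C$ define a diagram automorphism $\tau$ of $M$. On each chosen factor $\FF_C$, the operator $\psi^\ell$ induces an automorphism which sends $o$ to $c_Co$. Together these automorphisms form an element
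\[
A=n\,c\,t\,\tau,\qquad n\in N_M,\quad t\in\bar T .
\]
The group $N_c$ acts on $n$ by left multiplication, so $(U,n)$ identifies $Y$ with $\TT_c\times N_M$.

Up to a constant, $t$ is the image of $(t_1,t_2)$ under a homomorphism. On the subtorus where $t_1=1$ and $t_2\in\prod M_{\gamma C}$, this homomorphism is isomorphic to the covering $T\to\bar T$. Let $\hat\TT$ be a component of $\TT_c\times_{\bar T}T$. By (D2), the map $\hat\TT\to T$ is a split surjection of tori. Hence
\begin{equation}\label{cover}
\hat\TT\times_{\TT_c}Y\cong\TT'\times N_McT\tau
\end{equation}
for a torus $\TT'$, and on this cover $A$ lifts to the coset $M\tau$. Conjugation identifies $N_M\times N_McT\tau$ with the open subset $B_McB_M\tau$ of $M\tau$.

Let $W_C^\tau$ be the group of $\tau$-fixed elements in the Weyl group of $C$. We use the following description of the conjugation action of $M$ on $M\tau$ \cite{Mo,Sp}. Restriction to $T\tau$ identifies $\CC[M\tau]^M$ with the invariants of $\prod W_C^\tau$ on the torus $T/(1-\tau)T$. The general fibre of the quotient map is a single class $M/T^\tau$.

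Let $K_M$ be the fraction field of $\CC[M\tau]^M$. It has transcendence degree $k_0$, and it is algebraically closed in the function field of the variety \eqref{cover}. Let $d$ be the order of $\tau$. By Lemma \ref{F}(b), the ratios of the eigenvalues of $A^d\in M$ on each fundamental module are constant along Hamiltonian flows and $S$-orbits. So are the eigenvalues themselves, as their product is $1$. The field $K_M$ is algebraic over the fundamental characters of $A^d$, because the norm map $T/(1-\tau)T\to T^\tau$ is an isogeny. By Lemma \ref{leaf}(b), $K_M$ is therefore the algebraic closure of $K$ in the function field of \eqref{cover}.

\subsection{Degeneration of a chart}

\begin{proposition}\label{degen}
Let $\hat Y$ be the pullback of $Y$ under any isogeny onto $\TT_c$, and let $\hat K$ be the algebraic closure of $K$ in $\CC(\hat Y)$. Then $\Spec(\hat K\cdot\CC[\hat Y])$ contains a split $\hat K$-torus as an open subset.
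\end{proposition}

\begin{proof}
Since $c$ is long, $\fb_-\cap\Ad_c\fb_-$ acts on each chosen factor $\FF_C$ through $\fh$. By Proposition \ref{poisson}, each $\partial_i$ thus acts on $A$, and hence on $n$, by conjugation with a constant element of $\fh$. The same is true of $\fs$. So $\ft$ acts diagonally on $\CC[Y]$. This defines a grading by a torsion-free abelian group, for which the bracket is homogeneous.

Order the grading group, and write $\bar f$ for the top component of $f$. The operation $f\mapsto\bar f$ extends multiplicatively to fractions. It fixes the elements of $K$, since their ideals of denominators are graded.

Let $w_1,\dots,w_{\dim G}$ be the primes of the given chart of $G$, and let $\Lambda_0$ be its group of invariant Casimir monomials. The $\bar w_j$ have the same $S$-weights and the same log-canonical coefficients as the $w_j$. So the homomorphism $\CC[w^{\pm1}]\to\CC(G)$, $w_j\mapsto\bar w_j$, is Poisson and equivariant. If its kernel were nonzero, it would contain a nonzero element of $\CC[\Lambda_0]$. But the homomorphism is the identity there. Thus the $\bar w_j$ are algebraically independent. It follows that $\bar f\in\CC[\bar w^{\pm1}]$ for every $f\in\CC[G]$.

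In particular, $\CC[\bar w^{\pm1}]$ contains all homogeneous elements of $\CC[G]$, among them the $z_i$. Each $z_i$ is an $S$-eigenvector and is log-canonical with every homogeneous element, hence with the $\bar w_j$. So $z_i$ is a monomial in the $\bar w_j$ times an element of $K=\CC(\Lambda_0)$. Every homogeneous element of $\CC[Y]$ lies in $\CC[G]$ after multiplication by a monomial in the $z_i$. Therefore
\[
K\cdot\CC[Y][\bar w^{-1}]=K\cdot\CC[\bar w^{\pm1}],
\]
and this is a Laurent polynomial ring over $K$.

The algebra $\hat K\cdot\CC[\hat Y][\bar w^{-1}]$ is spanned over $\hat K$ by the group generated by the $\bar w_j$ and the characters of the covering torus. Modulo $\hat K^*$ this group is finitely generated and torsion-free. Its rank is the transcendence degree over $\hat K$. So the algebra is a Laurent polynomial ring over $\hat K$.
\end{proof}

\subsection{Picard groups}
Suppose that $W_C^\tau$ has rank at least two for some chosen $C$. We compute the Galois action on a Picard group, in the spirit of the rationality obstructions of \cite{CKPR}. Let $\hat Y$ be the cover \eqref{cover}, so that $\hat K=K_M$. Let $\mathcal P$ be the Picard group of its geometric generic fibre over $K_M$, tensored with $\QQ$.

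The geometric generic class $M/T^\tau$ has Picard group equal to the character lattice of $T^\tau$. The Galois group of $K_M$ acts on it through $\prod W_C^\tau$. Over $\QQ$ we obtain the sum of the reflection representations $\mathcal P_C$ of the groups $W_C^\tau$. The space $\mathcal P$ is the quotient of this sum by the classes of the components of the complement of $B_McB_M\tau$.

That complement is the union of the zero sets of minors, one for each simple root of $M$. Pull such a minor back to $M$ along the orbit map. We get a $B_M$-eigenvector whose weight is a sum of two fundamental weights. Each of its prime factors has a nonzero dominant weight, so there are at most two. For a root in $C$, the components of this principal divisor thus span a Galois-stable subspace of $\mathcal P_C$ of dimension at most one. This subspace is zero, as $\mathcal P_C$ is irreducible of dimension at least two. Hence, as a $W_C^\tau$-module, $\mathcal P$ is the sum of $\mathcal P_C$ and a trivial module.

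Now let $\mathcal E$ be the set of geometric components of the complement of the torus in Proposition \ref{degen}. The map $\QQ[\mathcal E]\to\mathcal P$ is surjective. Its kernel is spanned by divisors of characters of the torus. These are Galois invariant, because the torus is split. By complete reducibility, $W_C^\tau$ acts on $\mathcal E$, and $\QQ[\mathcal E]$ is again the sum of $\mathcal P_C$ and a trivial module. So the action is faithful, and every reflection acts as a transposition.

An irreducible reflection group with this property has type $A$. In rank at least two, $W_C^\tau$ has type $A$ only if $C$ has type $A$ and $\tau$ is trivial on $C$. Thus the cycle is linear.

\subsection{The Markoff cubic}
The only nonlinear case of rank one is $C$ of type $A_2$ with $\tau\ne1$. Then $M_C\tau$ is the variety of bilinear forms of determinant one on $\CC^3$, with $SL_3$ acting by change of basis. The condition $Ao=c_Co$ says that the Gram matrix is triangular.

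Enlarge the cover \eqref{cover} by adjoining square roots of the diagonal entries. Rescaling the basis makes the Gram matrix $\mathsf G$ unipotent, with entries $f_1,f_2,f_3$ off the diagonal. Then $\CC(\hat Y)=\Bbbk(f_1,f_2,f_3)$, where $\Bbbk$ is the function field of all the remaining factors. The invariant of the form is
\[
\delta=-\tfrac12\det(\mathsf G+\mathsf G^{\mathrm t})=f_1^2+f_2^2+f_3^2-f_1f_2f_3-4 .
\]
We have $\delta\in\hat K\subseteq\Bbbk(\delta)$. By Proposition \ref{degen}, $\CC(\hat Y)$ is purely transcendental over $\hat K$.

We derive a contradiction from the quaternion algebra $Q=(f_1^2-4,\delta)$, which is known from the arithmetic of Markoff surfaces \cite{CWX,LM}. The identity
\[
(f_1^2-4)(f_2^2-4)=(2f_3-f_1f_2)^2-4\delta
\]
and its permutations show that $Q=(f_i^2-4,\delta)$ for each $i$. Consider a discrete valuation trivial on $\hat K$. If some $f_i^2-4$ has even order, then $Q$ is unramified. Otherwise no $f_i$ has a pole and all $f_i^2-4$ vanish. The identity then makes $\delta$ a square in the residue field, and again $Q$ is unramified.

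An unramified Brauer class of a purely transcendental extension comes from the ground field. So $Q$ comes from a class $Q_0\in\Br\Bbbk(\delta)$. Regard $\CC(\hat Y)$ as the function field of a cubic surface over $\Bbbk(\delta)$. Its line at infinity $f_3=0$ gives a valuation with rational residue field, at which $f_1$ has a pole. In the completion $f_1^2-4$ is a square, so $Q$ splits there. Since $\Br\Bbbk(\delta)$ injects into the Brauer group of this completion, $Q_0=0$.

On the other hand, the residue of $Q$ along the divisor $\delta=0$ is the square class of $f_1^2-4$. This divisor is parametrized by
\[
(f_1,f_2,f_3)=(s+s^{-1},\ t+t^{-1},\ st+(st)^{-1}).
\]
The square root $s-s^{-1}$ of $f_1^2-4$ is not invariant under $(s,t)\mapsto(s^{-1},t^{-1})$. So the residue is nontrivial and $Q\ne0$. This contradiction completes the proof of Theorem \ref{main}. \qed

\begin{remark}
Equivariance is part of the conjecture \cite[Conjecture 3.2(iii)]{GSV12}. If $H_\gamma$ and $H_{\gamma'}$ have dimension at least two, it also follows from compatibility with the whole class. Indeed, let $S_2$ be a two-dimensional subtorus of either of them. Its bivector is the difference of two brackets of the class, so it is constant in the logarithmic coordinates of a cluster torus $\TT$. A nonempty intersection of an $S_2$-orbit with $\TT$ is then a closed leaf of a linear foliation, hence a two-dimensional torus. Being open in the orbit, it is the whole orbit.
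\end{remark}

\section{Applications to Poisson--Lie groups and their doubles}\label{sec:appl}

\subsection{The Gekhtman--Shapiro--Vainshtein conjecture}
Let $G$ be simple. Every component of $\Gamma$ then has type $A$. Otherwise it would contain the unique branching or the unique multiple edge of the diagram, and $\gamma$ would fix a node. So the only obstruction is a component of $\Pi_0$ which returns to itself reflected. For $SL_n$, a pair $(\gamma,\gamma')$ is called \emph{oriented} if both maps are increasing on each component of their domains.

\begin{theorem}
Let $G$ be simple and simply connected.
\begin{enumerate}
\item[(a)] If $G$ has type $B$, $C$, $D_{2n}$, $E$, $F$ or $G$, then every Belavin--Drinfeld class of Poisson--Lie brackets has a cluster structure.
\item[(b)] If $G=SL_n$, then the class of every oriented pair has a cluster structure.
\item[(c)] On $SL_8$ and on $Spin_{10}$ there are Belavin--Drinfeld Poisson--Lie brackets with no cluster structure.
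\end{enumerate}
\end{theorem}

\begin{proof}
(a) Here $\gamma'=\gamma$. Outside type $E_6$ we have $*=1$, so $\Phi$ is the identity on $\Gamma$.

In type $E_6$, conjugation by $*$ inverts both $\Phi$ and $\gamma*\gamma^{-1}*$. Their periodic sets $\Pi_0$ and $\gamma\Pi_0$ are therefore $*$-stable. Let $\Pi_1$ be the union of the components of $\Pi_0$ with at least two nodes. There are four nonempty $*$-stable subdiagrams all of whose components have type $A$ and at least two nodes. Their types $A_2$, $A_3$, $2A_2$, $A_5$ are distinct. Hence $\gamma\Pi_1=\Pi_1$, and so $\Pi_1$ is empty.

(b) The map $*$ occurs twice in $\Phi$, so $\Phi$ is increasing on each component.

(c) We use the Bourbaki numbering. For $SL_8$ let $\gamma$ send $1,2,6,7$ to $5,6,3,2$. Then $\Phi$ interchanges the two nodes of the component $\{1,2\}$. For $Spin_{10}$ let $\gamma$ send $4,3,5$ to $3,2,1$. Then $\Phi$ fixes $3$ and interchanges $4$ and $5$.
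\end{proof}

\subsection{Drinfeld doubles}
The double bracket on $G\times G$ is defined by the decompositions of $\fg\oplus\fg$ into the diagonal and $\fl$, and into the diagonal and $\fl'$. For a function with gradient $(\xi_1,\xi_2)$, write $(\xi_1,-\xi_2)=(l_1,l_2)-(\zeta,\zeta)$ with $l\in\fl$. Define $l'\in\fl'$ and $\zeta'$ in the same way from the elements $\Ad_{g_i}^{-1}\xi_i$. Up to a constant factor, the Hamiltonian vector field is $\dot g_i=l_ig_i-g_il_i'=\zeta g_i-g_i\zeta'$. The torus $S$ acts diagonally.

\begin{theorem}
Let $G$ be simple and simply connected, and let $(\gamma,\gamma')$ be any pair of Belavin--Drinfeld maps. The double has a cluster structure if and only if $G=SL_n$ and all cycles of $(\gamma,\gamma')$ are linear.
\end{theorem}

\begin{proof}
Put $a_1=(l_1,\zeta)$ and $a_2=(\zeta,l_2)$, and define $a'$ in the same way. Then $a_1-a_2=(\xi_1,\xi_2)$, and the Hamiltonian field has the form \eqref{ham} for the semisimple group $G\times G$. The pairs $(a_1,a_2)$ form a subalgebra \eqref{l}, with the Belavin--Drinfeld map
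\[
\alpha^{(2)}\mapsto\alpha^{(1)}\quad(\alpha\in\Pi),\qquad\alpha^{(1)}\mapsto(\gamma\alpha)^{(2)}\quad(\alpha\in\Gamma).
\]
Its torus is the diagonal copy of $H_\gamma$. The same applies to $\gamma'$. The resulting partial symmetry is $\Phi$ on the first copy of $\Pi$ and the identity on the second. So the cycles are those of $(\gamma,\gamma')$ together with the whole diagram $\Pi$. Now apply Theorem \ref{main}.
\end{proof}

For the standard bracket on $SL_n$ such a structure was constructed in \cite{GSV18}, and for aperiodic oriented pairs in \cite{V}. Outside type $A$, the theorem shows that even the standard double has none.

We end with two questions which our arguments leave open.

1. For which pairs do the cluster variables generate $\CC[G]$ once the frozen variables are inverted? For double Bruhat cells with the standard bracket, this generation property is a theorem of Goodearl and Yakimov \cite{GY}.

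2. When all cycles are linear, is the corresponding twist of the quantized coordinate ring of $G$ a generalized upper quantum cluster algebra?

\end{document}
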